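# Regularity of stationary points for neo-Hookean energies in two dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper concerns mappings $u$ of an open set $\Omega\subset\mathbf R^2$ into $\mathbf R^2$ which are stationary for the integral

$$I(u)=\int_\Omega F(\nabla u),\qquad F(X)=\tfrac12|X|^2+h(\det X),\tag{1.1}$$

where $h$ is smooth and convex. *Stationary* means that the first variation vanishes under variations of both the dependent and the independent variables, so that

$$\operatorname{div}DF(\nabla u)=0,\qquad \operatorname{div}\big(F(\nabla u)\,\mathrm{Id}-\nabla u^tDF(\nabla u)\big)=0\tag{1.2}$$

in the sense of distributions. The integrands (1.1) are the compressible neo-Hookean energies of plane elasticity. They are strongly polyconvex. They can be made convex by adding a null Lagrangian only if the oscillation of $h'$ is at most $2$, and we impose no restriction of this kind.

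Müller and Šverák [MS 03] showed that, for strongly quasiconvex $F$ on $2\times2$ matrices, the first equation in (1.2) can have Lipschitz solutions which are nowhere $C^1$. Székelyhidi [Sz 04] obtained the same for polyconvex $F$. Minimizers are smooth outside a closed null set ([Ev 86], [AF 87]; see [KM 07], [DKMS 26] for its dimension). This set need not be empty: Guerra and Tione [GT 26b] recently found a singular Lipschitz minimizer from $\mathbf R^2$ to $\mathbf R^6$ for a smooth strongly polyconvex integrand.

Two questions therefore arise for the energies of elasticity. The first is whether the second equation in (1.2) restores regularity ([KMS 03], [DDKT 21]). The second is whether minimizers are smooth everywhere [Ba 02]. Positive results for stationary points are known for the area and integrands close to it ([Ti 21], [DT 22], [HMT 23]) and for conformally invariant energies [GT 26a]. For (1.1), Bauman, Owen and Phillips ([BOP 91a], [BOP 91b]) proved maximum principles for classical solutions, and higher regularity for solutions already known to be $C^{1,\beta}$. As far as we know, neither the partial regularity of Lipschitz stationary points of (1.1) nor the full regularity of its Lipschitz minimizers was known.

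Our first main result, Theorem 3.1, says that *for every smooth convex $h$, every Lipschitz stationary point of* (1.1) *is smooth*. It comes with interior estimates, and it has a version for mappings into $\mathbf R^m$ for every $m$. The second, Theorem 4.1, removes the Lipschitz assumption when $h''(t)=O(|t|^{-3})$: *every stationary point in $W^{1,2}$, and in particular every minimizer, is smooth*. An example is $h(t)=K\sqrt{1+t^2}$ with $K$ arbitrarily large.

As an application we treat energies which blow up as $\det X\to0$. By Theorem 5.1, a minimizer is smooth on every open set where $\log\det\nabla u$ is bounded. For energies such as $\frac12|X|^2+1/\det X$, a positive lower bound on the determinant is enough.

The proof uses a scalar function $z(\nabla u)$ which was introduced in [BOP 91a] and satisfies a maximum principle for classical solutions. The main new point is that $z$ can be used with no regularity at all. If $z(\nabla u)\le z(A)$ for a matrix $A$, then a certain vector field built from $u$ and $A$ is monotone. This yields both a Caccioppoli inequality and a unique continuation property.

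We should stress two limitations. The method depends on the form of (1.1) and does not treat general polyconvex integrands. For energies which blow up, we do not prove that the determinant of a minimizer stays away from zero.

## 2. Preliminaries

In Sections 2 and 3 we allow $u\colon\Omega\to\mathbf R^m$ with $m\ge2$. For an $m\times2$ matrix $X$ with columns $X_1,X_2$, let $J(X)=X_1\wedge X_2\in\Lambda^2\mathbf R^m$. Thus $|J(X)|^2=\det(X^tX)$, and $J=\det$ when $m=2$. We consider

$$F(X)=\tfrac12|X|^2+h(J(X)),$$

where $h\colon\Lambda^2\mathbf R^m\to\mathbf R$ is smooth and convex. *When $m\ge3$ we assume that $h(J)$ depends only on $|J|$.* In all cases $F$ is invariant under rotations of the domain and of the target.

We use the following functions of $X$:

$$d=Dh(J),\qquad g=d\cdot J-h(J),\qquad z=\tfrac12|X|^2+g,$$

$$\sigma=DF,\qquad T=F\,\mathrm{Id}-X^t\sigma .$$

The same letters denote their compositions with $\nabla u$. A mapping $u\in W^{1,2}_{\rm loc}$ is *stationary* if $\sigma$ and $T$ are locally integrable and satisfy (1.2). The rescalings $u(x_0+rx)/r$ preserve stationarity. We write $B_r$ for a disc of radius $r$, centered at $0$ unless stated otherwise, and $\langle w\rangle_r$ for the mean of $w$ over it.

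From $\sigma(X)\cdot Y=X\cdot Y+d\cdot(Y_1\wedge X_2+X_1\wedge Y_2)$ we obtain

$$T=(\tfrac12|X|^2-g)\,\mathrm{Id}-X^tX,\qquad \operatorname{cof}T=X^tX-z\,\mathrm{Id}.$$

The second equation in (1.2) says that the rows of $\operatorname{cof}T$ are curl-free. Hence in each disc there is an $\mathbf R^2$-valued function $\psi$ with

$$\nabla\psi=\operatorname{cof}T=\nabla u^t\nabla u-z\,\mathrm{Id}.\tag{2.1}$$

Given two matrices $X,X'$, we let $[f]=f(X')-f(X)$ and $d'=d(X')$. Since $J$ is quadratic and $h$ is convex,

$$[\sigma]\cdot[X]=|[X]|^2+[d]\cdot[J]+(d+d')\cdot J([X]),\qquad [d]\cdot[J]\ge0 .\tag{2.2}$$

For an $\mathbf R^2$-valued $W\in W^{1,2}$, a cut-off function $\eta\geq 0$ and a constant $c$, integration by parts gives

$$\Big|\int\eta^2\det\nabla W\Big|\le C\int\eta\,|\nabla\eta|\,|\nabla W|\,|W-c| .\tag{2.3}$$

We have $D^2F(X)(Y,Y)\ge|Y|^2$ when $Y$ has rank one. The linear theory of Legendre–Hadamard systems is therefore available [Gi 83]. In particular, $C^{1,\alpha}$ solutions of $\operatorname{div}\sigma=0$ are smooth, and all derivatives are bounded in the interior in terms of the $C^{\alpha}$ norm of $\nabla u$.

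For $m=2$, the following maximum principle goes back to [BOP 91a]. We include a proof.

**Lemma 2.1.** *Let $u$ be a smooth stationary mapping of a disc with $|\nabla u|\le L$. Then*

$$\Delta z\ge c|\nabla^2u|^2-C|\nabla z|^2,$$

*where $c,C>0$ depend only on $L$ and $h$. If $z$ attains its supremum in the disc, then $u$ is affine.*

*Proof.* Subscripts on $u$ and $z$ denote derivatives. Taking the curl of (2.1) gives

$$z_1=u_2\cdot u_{12}-u_1\cdot u_{22},\qquad z_2=u_1\cdot u_{12}-u_2\cdot u_{11},$$

and hence

$$\Delta z=2|u_{12}|^2-2u_{11}\cdot u_{22}.\tag{2.4}$$

The first equation in (1.2) says that, for every $n\in\mathbf R^m$,

$$n\cdot\Delta u+\partial_1d\cdot(n\wedge u_2)+\partial_2d\cdot(u_1\wedge n)=0 .$$

At a given point we may assume, after rotations, that $u_1=\lambda_1e_1$ and $u_2=\lambda_2e_2$. There $D^2h$ acts as a number $\kappa\ge0$ on $e_1\wedge e_2$, and as a number $\kappa'\ge0$ on its orthogonal complement. Taking $n=e_1$ and $n=e_2$ we get

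$$\Delta u^1+\kappa\lambda_2(\lambda_2u^1_{11}+\lambda_1u^2_{12})=0,\qquad \Delta u^2+\kappa\lambda_1(\lambda_2u^1_{12}+\lambda_1u^2_{22})=0 .$$

We substitute $\lambda_2u^2_{12}=z_1+\lambda_1u^1_{22}$ and $\lambda_1u^1_{12}=z_2+\lambda_2u^2_{11}$, and find

$$(1+\kappa\lambda_2^2)u^\alpha_{11}+(1+\kappa\lambda_1^2)u^\alpha_{22}=-\kappa\lambda_\alpha z_\alpha,\qquad\alpha=1,2 .$$

For $\alpha\ge3$, the choice $n=e_\alpha$ gives the same equation with $\kappa'$ in place of $\kappa$ and with right-hand side zero.

So each component $w$ of $u$ satisfies $pw_{11}+qw_{22}=r$, with $1\le p,q\le C$ and $|r|\le C|\nabla z|$. Therefore

$$-2pq\,w_{11}w_{22}=p^2w_{11}^2+q^2w_{22}^2-r^2,$$

and the inequality follows from (2.4). It shows that $e^{Cz}$ is subharmonic. If $z$ attains its supremum, it is constant, and then the inequality gives $\nabla^2u=0$. ∎

## 3. Lipschitz solutions

The purpose of this section is to prove the following statement.

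**Theorem 3.1.** *Let $F$ be as in Section 2, and let $u\colon B_1\to\mathbf R^m$ be stationary with $|\nabla u|\le L$ a.e. Then $u$ is smooth, and*

$$\|\nabla u\|_{C^k(B_{1/2})}\le C(k,L,h)\qquad\text{for every }k .$$

The proof is completed in Section 3.4. The idea is that a point where $z$ is close to its supremum must be regular, in a neighborhood of definite size. Near any other point the supremum of $z$ drops by a fixed amount, and this can happen only finitely many times.

Throughout the section all mappings are stationary and satisfy $|\nabla u|\le L$. Constants depend only on $L$ and $h$.

### 3.1. The basic inequality

Given a matrix $A$, we set

$$v=u-Ax,\qquad Y=\nabla v,\qquad \zeta=z(A)-z(\nabla u),$$

$$V=\psi-2A^tu+\big(A^tA+z(A)\,\mathrm{Id}\big)x .$$

By (2.1),

$$\nabla V=Y^tY+\zeta\,\mathrm{Id}+(Y^tA-A^tY).\tag{3.1}$$

The last term is antisymmetric. Thus $V$ is monotone if $\zeta\ge0$. Adding an antisymmetric matrix to a symmetric $2\times2$ matrix does not decrease the determinant, so for either sign of $\zeta$

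$$\det\nabla V\ge\det(Y^tY+\zeta\,\mathrm{Id})\ge|J(Y)|^2+\zeta|Y|^2 .\tag{3.2}$$

**Lemma 3.1.** *There is $\varepsilon_1>0$ with the following property. If $|A|\le L+1$ and $z(\nabla u)\le z(A)+\varepsilon_1$ a.e. in $B_{2r}$, then*

$$\langle|\nabla u-A|^2\rangle_r\le C\,\langle|\nabla u-A|\rangle_{2r}^2 .$$

*Proof.* We use (2.2) with $X=A$ and $X'=\nabla u$. Since $|[d]|\le C|Y|$, there is a constant $K>0$ such that

$$[\sigma]\cdot Y-2d(A)\cdot J(Y)\ge|Y|^2+[d]\cdot J(Y)\ge\tfrac12|Y|^2-K|J(Y)|^2 .$$

Let $\varepsilon_1=1/(4K)$. Then (3.2) gives

$$\tfrac14|Y|^2\le[\sigma]\cdot Y-2d(A)\cdot J(Y)+K\det\nabla V .$$

We multiply by $\eta^2$, where $\eta$ is a cut-off between $B_r$ and $B_{2r}$, and integrate. For the first term on the right we use $\operatorname{div}[\sigma]=0$, and for the other two we use (2.3). Since $|[\sigma]|+|\nabla V|\le C|Y|$, we obtain

$$\int_{B_r}|Y|^2\le\frac C{r^2}\int_{B_{2r}}\big(|v-\langle v\rangle_{2r}|^2+|V-\langle V\rangle_{2r}|^2\big).$$

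By the Sobolev–Poincaré inequality in the plane, the last integral is at most $C(\int_{B_{2r}}|Y|)^2$. ∎

### 3.2. Small excess

With Lemma 3.1 in place of minimality, the usual linearization argument (see [Ev 86]) applies.

**Lemma 3.2.** *There is $\varepsilon>0$ with the following property. Let $|A|\le L$, let $z(\nabla u)\le z(A)+\varepsilon$ a.e. in $B_1$, and let $\langle|\nabla u-A|^2\rangle_1\le\varepsilon$. Then $u$ is smooth in $B_{1/2}$ and $\|\nabla u\|_{C^k(B_{1/2})}\le C_k$ for all $k$.*

*Proof.* We take $\varepsilon\le\varepsilon_1/2$. Then there is $\rho\in(0,1)$ such that Lemma 3.1 applies to every matrix within distance $\rho$ of $A$.

Consider a disc in $B_1$, rescaled to unit size, and a matrix $A_0$ with $|A_0-A|\le\rho/2$. Suppose that $E=\langle|\nabla u-A_0|^2\rangle_1$ is small. The function $v=u-A_0x$ satisfies

$$\operatorname{div}\big(D^2F(A_0)\nabla v\big)=\operatorname{div}e,\qquad|e|\le C|\nabla v|^2 .$$

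As $\nabla v$ is bounded, $\|e\|_{L^{3/2}}\le CE^{2/3}$. We extend $e$ by zero and solve the same system in $\mathbf R^2$. This gives $v_1$ with $\|\nabla v_1\|_{L^{3/2}}\le CE^{2/3}$. The difference $v_0=v-v_1$ solves the homogeneous system in $B_1$, so $|\nabla v_0|+|\nabla^2v_0|\le CE^{1/2}$ in $B_{1/2}$.

Let $A_1=A_0+\nabla v_0(0)$. Then $|A_1-A_0|\le CE^{1/2}$, and for $\theta<1/4$ Lemma 3.1 gives

$$\langle|\nabla u-A_1|^2\rangle_\theta\le C\big(\theta E^{1/2}+\theta^{-2}E^{2/3}\big)^2 .$$

If we fix $\theta$ small, the right-hand side is at most $E/4$ for all small $E$.

We iterate this step, starting with $A_0=A$ on any disc of radius $1/4$ centered in $B_{3/4}$. All the matrices stay within $C\varepsilon^{1/2}\le\rho/2$ of $A$. By Campanato's criterion, $\nabla u$ is bounded in $C^\alpha(B_{3/4})$, and the lemma follows. ∎

### 3.3. Unique continuation

In this subsection $|A|\le L$, and $u_k$ is a sequence of stationary mappings satisfying

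$$z(\nabla u_k)\le z(A)+\delta_k\quad\text{a.e.},\qquad\delta_k\to0 .\tag{3.3}$$

We write $Y_k=\nabla u_k-A$.

**Lemma 3.3.** *Let $u_k$ be defined in $B_{R_k}$, with $R_k\to\infty$. If $Y_k\to0$ in $L^2_{\rm loc}(\{x_2<0\})$, then $Y_k\to0$ in $L^2_{\rm loc}(\mathbf R^2)$.*

*Proof.* It is enough to prove this for a subsequence. We form $v_k,V_k,\zeta_k$ as in Section 3.1. After subtracting constants, $v_k\to v$ and $V_k\to V$ locally uniformly, where $v$ and $V$ are Lipschitz and vanish in $\{x_2<0\}$. We may also assume that, weakly\*,

$$Y_k^tY_k\to G,\qquad\zeta_k\to\zeta,\qquad\sigma(\nabla u_k)-\sigma(A)\to\Sigma .$$

Here $G\ge0$, and $\zeta\ge0$ by (3.3). The field $\Sigma$ is bounded and divergence-free, and it vanishes in $\{x_2<0\}$.

By (3.1), the symmetric part of $\nabla V$ is $G+\zeta\,\mathrm{Id}\ge0$, so $V$ is monotone. Hence $V(x)\cdot(x-y)\ge0$ for all $x$, and all $y$ with $y_2<0$. Letting $y_1\to\pm\infty$, we see that the first component $V^1$ vanishes identically.

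It follows that $G_{11}+\zeta=0$. Thus $\zeta=0$ and $G_{11}=G_{12}=0$, and consequently $\partial_1V^2=0$. We conclude that

- $Y_ke_1\to0$ in $L^2_{\rm loc}$, so that $v=v(x_2)$;
- the weak\* limit of $|Y_k|^2$ is $G_{22}=\partial_2V^2$, which is a function $e(x_2)$ of $x_2$ alone.

In particular, $J(Y_k)\to0$ in $L^2_{\rm loc}$. Integration by parts shows that $(\sigma(\nabla u_k)-\sigma(A))\cdot Y_k$ converges to $\Sigma\cdot\nabla v$ in distributions. Passing to the limit in (2.2), we obtain

$$e(x_2)\le\Sigma e_2\cdot v'(x_2)\quad\text{a.e.}$$

Fix $s>0$ and a nonnegative $\eta\in C_c^\infty(\mathbf R)$ with integral $1$. We test $\operatorname{div}\Sigma=0$ with the function which equals $\eta(x_1/R)(v(x_2)-v(s))$ for $x_2<s$ and vanishes for $x_2\ge s$. This is allowed because $\Sigma=0$ in $\{x_2<0\}$. We get

$$R\int_0^se\le\int_{\{0<x_2<s\}}\eta(x_1/R)\,\Sigma e_2\cdot v'=-\frac1R\int_{\{0<x_2<s\}}\eta'(x_1/R)\,\Sigma e_1\cd(v-v(s)) .$$

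The right-hand side stays bounded as $R\to\infty$. Hence $e=0$. ∎

**Lemma 3.4.** *Let $u_k$ be defined in a disc $B$. If $Y_k\to0$ in $L^2$ on some smaller disc, then $Y_k\to0$ in $L^2_{\rm loc}(B)$.*

*Proof.* We may assume that $|Y_k|^2\to e$ weakly\*. Let $O$ be the largest open subset of $B$ in which $e=0$ a.e. It is not empty. If $O\ne B$, there are a disc $D\subset O$ with $\overline D\subset B$ and a point $x_0\in\partial D\setminus O$. After a translation and a rotation, $x_0=0$ and the outer normal of $D$ at $0$ is $e_2$.

Take $r_j\to0$, and choose $k_j\ge j$ so large that

$$\int_D|Y_{k_j}|^2\le r_j^3,\qquad\big|\langle|Y_{k_j}|^2-e\rangle_{r_j}\big|\le1/j .$$

Lemma 3.3 applies to the mappings $u_{k_j}(r_jx)/r_j$. Hence $\langle e\rangle_{r_j}\to0$.

Fix $r$ with $\langle e\rangle_r<\varepsilon$. For large $k$, Lemma 3.2 applies to $u_k$ in $B_r$. Along a subsequence, $\nabla u_k$ therefore converges smoothly in $B_{r/2}$ to the gradient of a smooth stationary mapping $u$. We have $z(\nabla u)\le z(A)$, and $\nabla u=A$ in $D\cap B_{r/2}$. By Lemma 2.1, $\nabla u=A$ in all of $B_{r/2}$. Thus $0\in O$, a contradiction. ∎

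### 3.4. Proof of Theorem 3.1

We first treat points where $z$ is almost maximal.

**Lemma 3.5.** *There is $\delta\in(0,\varepsilon]$ with the following property. Let $0$ be a Lebesgue point of $\nabla u$, with value $A$, and let $z(\nabla u)\le z(A)+\delta$ a.e. in $B_1$. Then $\langle|\nabla u-A|^2\rangle_{1/2}\le\varepsilon$.*

*Proof.* Suppose the assertion fails for $u_k$, $A_k$ and $\delta_k\to0$. Since $0$ is a Lebesgue point, there is $r_k<1/2$ with $\langle|\nabla u_k-A_k|^2\rangle_{r_k}=\varepsilon$. We rescale by $r_k$. The new mappings, still denoted by $u_k$, are defined in $B_2$ and satisfy

$$\langle|\nabla u_k-A_k|^2\rangle_1=\varepsilon .\tag{3.4}$$

We may assume that $A_k\to A$, so that (3.3) holds.

By Lemma 3.2, a subsequence of $\nabla u_k$ converges smoothly in $B_{1/2}$ to some $\nabla u$, and $\nabla u(0)=A$. The function $z(\nabla u)$ has a maximum at $0$. By Lemma 2.1, $\nabla u=A$ in $B_{1/2}$. By Lemma 3.4, $\nabla u_k\to A$ in $L^2(B_1)$. This contradicts (3.4). ∎

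Now let $u$ be as in the theorem. Let $r_j=16^{-j}$, and let $M_j$ be the essential supremum of $z(\nabla u)$ in $B_{r_j}$. Since $|M_j|\le C$, there is an index $j\le j_0(L,h)$ with $M_{j+1}>M_j-\delta$. We can then choose a Lebesgue point $y\in B_{r_{j+1}}$ of $\nabla u$ with $z(\nabla u(y))>M_j-\delta$.

We apply Lemma 3.5 in the disc of radius $r_j/2$ about $y$, and then Lemma 3.2 in the disc of radius $r_j/4$ about $y$. It follows that $u$ is smooth, with bounds, in the disc of radius $r_j/8$ about $y$. This disc contains $B_{r_{j+1}}$. The same argument applies around every point of $B_1$, and the theorem is proved. ∎

*Remark.* The estimate shows that stationary mappings with uniformly bounded gradients have gradients which are precompact in $C^\infty_{\rm loc}$. By scaling, it also shows that a Lipschitz stationary mapping defined in the whole plane is affine.

## 4. Solutions with finite energy

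From now on $m=2$. In this section $h\colon\mathbf R\to\mathbf R$ is smooth and satisfies

$$0\le h''(t)\le C(1+|t|)^{-3}.\tag{4.1}$$

Then $d$ and $g$ are bounded, and $|\sigma|^2+|T|\le C(1+|X|^2)$. Hence every local minimizer in $W^{1,2}$ is stationary.

**Theorem 4.1.** *Assume* (4.1). *Then every stationary mapping $u\in W^{1,2}(B_4,\mathbf R^2)$ is smooth. For each $k$, the norm $\|\nabla u\|_{C^k(B_{1/2})}$ is bounded in terms of $k$, $h$ and $\int_{B_4}|\nabla u|^2$.*

By Theorem 3.1, it is enough to bound $\nabla u$ in $B_1$. The idea is that for large matrices a combination of the two equations (1.2) is monotone. Its ellipticity degenerates as the matrices grow, but only polynomially. The set where monotonicity fails is exponentially small, which is enough to compensate.

Lipschitz bounds have been derived from the Hopf differential in [IKO 13], and from the behavior of the integrand at infinity in [CE 86]. The iteration below uses Widman's hole filling [Wi 71].

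### 4.1. Large matrices

Adding a linear function to $h$ does not change (1.2). We may therefore assume that $h'(\pm\infty)=\pm D$ for some $D\ge0$.

In complex notation we write $X\xi=a\xi+b\bar\xi$, and we set $\Phi=2a\bar b$. Then

$$|X|^2=2(|a|^2+|b|^2),\qquad J=|a|^2-|b|^2,\qquad\tfrac14|X|^4=J^2+|\Phi|^2,$$

$$T=-g\,\mathrm{Id}-\begin{pmatrix}\operatorname{Re}\Phi&-\operatorname{Im}\Phi\\-\operatorname{Im}\Phi&-\operatorname{Re}\Phi\end{pmatrix}.$$

The equation $\operatorname{div}T=0$ becomes $\bar\partial\Phi=-\partial g$. Let $S$ be the Beurling transform. For every disc $B$ and every constant $c$,

$$\Phi+S\big((g-c)1_B\big)\quad\text{is holomorphic in }B .\tag{4.2}$$

Recall that $S$ maps $L^\infty\cap L^2$ into BMO, and that its norm on $L^p$ is at most $Cp$ for $p\ge2$ [AIM 09]. Since $g$ is bounded, $\Phi$ and $T$ lie locally in BMO, and hence in every $L^p_{\rm loc}$.

For parameters $1\le\lambda\le\infty$ and $\mu\ge1$ we define

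$$f(X)=(1+|\Phi|)\big(1_{\{|X|<\lambda\}}+1_{\{|\Phi|>\mu^2\}}\big),\qquad Q=|[X]|^2+[d][J]+\lambda^{-2}|[T]|^2 .$$

**Lemma 4.1.** *There are constants $\lambda_0,K,C$, depending only on $h$, such that for $\lambda\ge\lambda_0$, $\mu\ge1$ and all $X,X'$,*

$$Q\le2\big([\sigma]\cdot[X]-K\lambda^{-2}\det[T]\big)+C\big(f(X)+f(X')\big),\tag{4.3}$$

$$|[\sigma]|\le C\mu\,Q^{1/2}+Cf(X)^{1/2}.\tag{4.4}$$

*Proof.* By the Cauchy–Schwarz inequality, $g'(t)=th''(t)$ and (4.1),

$$[d]^2+[g]^2\le C[d][J].\tag{4.5}$$

Let $\alpha=|a|+|a'|$, $\beta=|b|+|b'|$ and $s=(\alpha-\beta)/(\alpha+\beta)$. We have

$$\tfrac12[\Phi]=a'[\bar b]+[a]\bar b=a[\bar b]+[a]\bar b',$$

and therefore $\big|\,\alpha|[b]|-\beta|[a]|\,\big|\le|[\Phi]|$. Since $\det[X]=|[a]|^2-|[b]|^2$, this implies

$$\Big|\det[X]-s\big(|[a]|+|[b]|\big)^2\Big|\le C\,\frac{|[\Phi]|\,|[X]|}{|X|+|X'|}.$$

We claim that $(d+d')s\ge-1/4$ when $|X|+|X'|\ge\Lambda$, for a suitable constant $\Lambda$. This is clear if $|s|\le s_0=1/(8D+1)$. If $s>s_0$, one of the two matrices has $|a|-|b|\ge s_0(\alpha+\beta)/2$. Its determinant is then large and positive, so its value of $d$ is at least $D-1/4$. Hence $d+d'\ge-1/4$, and the claim follows. The case $s<-s_0$ is symmetric.

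For $|X|+|X'|\ge\Lambda$, identity (2.2) now gives

$$[\sigma]\cdot[X]\ge\tfrac12|[X]|^2+[d][J]-K_0\frac{|[\Phi]|^2}{(|X|+|X'|)^2}.$$

Since $|\Phi|\le\frac12|X|^2$, this inequality holds for *all* pairs if its last term is replaced by $-C(1+|[\Phi]|)$. We take $\lambda_0\ge\Lambda$, and we use the first form when $|X|+|X'|\ge\lambda$ and the second otherwise. In both cases

$$[\sigma]\cdot[X]\ge\tfrac12|[X]|^2+[d][J]-K_0\lambda^{-2}|[\Phi]|^2-C\big(f(X)+f(X')\big).$$

Now $-\det[T]=|[\Phi]|^2-[g]^2$ and $|[T]|^2=2(|[\Phi]|^2+[g]^2)$. Taking $K=K_0+1$ and $\lambda_0$ large, we obtain (4.3) from (4.5).

For (4.4) we write $[\sigma]=[X]+d'\operatorname{cof}[X]+[d]\operatorname{cof}X$. We claim that

$$|[d]|\,|X|\le C|[X]|+2(1+|\Phi(X)|)^{1/2}|[d]| .$$

This is clear if $|X|^2\le4(1+|\Phi(X)|)$. It is also clear if $|[X]|\ge|X|/10$, because $d$ is bounded. In the remaining case $|X|>2$, and $|J|\ge|X|^2/4$ on the whole segment from $X$ to $X'$. Then (4.1) gives $|[d]|\le C|X|^{-5}|[X]|$, which proves the claim.

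If $|\Phi(X)|\le\mu^2$, the claim and (4.5) give (4.4). Otherwise (4.4) follows from the claim and the boundedness of $d$. ∎

### 4.2. Decay of the excess

For discs with a common center, we set

$$E_\lambda(r)=\big\langle|\nabla u-\langle\nabla u\rangle_r|^2+\lambda^{-2}|T-\langle T\rangle_r|^2\big\rangle_r .$$

**Lemma 4.2.** *Let $u\in W^{1,2}(B_1)$ be stationary, with $T\in L^2(B_1)$. For $\lambda_0\le\lambda\le\infty$, $\mu\ge1$ and $n\ge0$,*

$$E_\lambda(2^{-n})\le C\mu^2(1-c/\mu)^nE_\lambda(1)+C4^n\int_{B_{3/4}}f(\nabla u),$$

*where $C$ and $c\in(0,1/2]$ depend only on $h$.*

*Proof.* We may assume that $n\ge3$. Let $\theta=2^{-n}$, and let $N$ denote the integral in the statement. Set $W=(u,\psi/\lambda)$. We fix a vector $t$ with $|t|\le2\theta$ and apply Lemma 4.1 with $X=\nabla u(x)$ and $X'=\nabla u(x+t)$. Brackets now denote increments from $x$ to $x+t$. Note that $|\nabla[W]|^2\le Q$ and $\det[T]=\det\nabla[\psi]$.

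Let $\eta$ be a cut-off supported in $B_{1/2}$, and let $w$ be a constant vector. We multiply (4.3) by $\eta^2$ and integrate. Using $\operatorname{div}[\sigma]=0$, (2.3) and (4.4), we obtain

$$\int\eta^2Q\le C\int\eta\,|\nabla\eta|\,\big(\mu Q^{1/2}+f^{1/2}\big)\,|[W]-w|+CN .\tag{4.6}$$

Write $q(\rho)=\int_{B_\rho}Q$. We first take $\eta$ to be a cut-off between $B_{1/4}$ and $B_{1/2}$, and $w=\langle\nabla W\rangle_1t$. Young's inequality gives

$$q(1/4)\le C\mu^2\theta^2E_\lambda(1)+CN .$$

Next, for $\rho\le1/8$, we take $\eta$ to be a cut-off between $B_\rho$ and $B_{2\rho}$, and $w$ to be the mean of $[W]$ over the annulus between them. The Cauchy–Schwarz and Poincaré inequalities on the annulus turn (4.6) into

$$q(\rho)\le C\mu\big(q(2\rho)-q(\rho)\big)+CN .$$

It is important that $\mu$ appears here to the first power only. With $\gamma=C\mu/(1+C\mu)$, the last inequality reads $q(\rho)\le\gamma q(2\rho)+(1-\gamma)CN$. Iteration gives

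$$q(\theta)\le\gamma^{n-2}q(1/4)+CN .$$

Finally, averaging over $t$ shows that $E_\lambda(\theta)\le C\theta^{-2}\sup_tq(\theta)$. This proves the lemma. ∎

### 4.3. Proof of Theorem 4.1

Constants may now also depend on $\int_{B_4}|\nabla u|^2$. We consider discs of radius $r\le1$ with a common center $x\in B_2$. By (4.2),

$$\langle|T-\langle T\rangle_r|^2\rangle_r\le C,\qquad\langle|\Phi|\rangle_1\le C .\tag{4.7}$$

Let $\varphi(r)=|\langle\Phi\rangle_r|$. We apply Lemma 4.2 with $\lambda=\infty$, $\mu=1$ and a suitable fixed $n$. This gives $E_\infty(2^{-n}r)\le\frac12E_\infty(r)+C(1+\varphi(r))$, and hence

$$E_\infty(r)\le C\Big(1+\sup_{r\le s\le1}\varphi(s)\Big).\tag{4.8}$$

We first bound $\Phi$, and then $\nabla u$.

*Step 1: $\Phi$ is bounded in $B_2$.* Let $\lambda$ be a large number, and let $\mu=3\lambda$. The constants in this step do not depend on $\lambda$.

Suppose that $3\lambda^2\le\varphi(r)\le5\lambda^2$ for some $r$, and rescale the disc $B_r$ to unit size. Where $|\Phi-\langle\Phi\rangle_1|\le\lambda^2$, we have $|X|\ge\lambda$ and $|\Phi|\le\mu^2$, so that $f=0$. Elsewhere $f\le C|\Phi-\langle\Phi\rangle_1|$.

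Let $P=\langle|T-\langle T\rangle_1|^2\rangle_1$, so that $P\le C$ and $P\le\lambda^2E_\lambda(1)$. By (4.2),

$$\Phi-\langle\Phi\rangle_1=H-S\big((g-\langle g\rangle_1)1_{B_1}\big),$$

where $H$ is holomorphic and $|H|\le CP^{1/2}$ in $B_{3/4}$. Since $g$ is bounded, it follows that for all $p\ge2$

$$\int_{B_{3/4}}|\Phi-\langle\Phi\rangle_1|^p\le(Cp)^pP .$$

We choose $p=\lambda^{7/4}$. For large $\lambda$, Chebyshev's inequality gives

$$\int_{B_{3/4}}f\le C\lambda^4(Cp/\lambda^2)^pE_\lambda(1)\le C\lambda^4e^{-\lambda^{7/4}}E_\lambda(1).$$

Let $n_0=\lceil\lambda^{3/2}\rceil$. For large $\lambda$, Lemma 4.2 now yields, in the original variables,

$$E_\lambda(2^{-n}r)\le C\lambda^2E_\lambda(r)\quad(0\le n\le n_0),\qquad E_\lambda(2^{-n_0}r)\le\lambda^{-10}E_\lambda(r).\tag{4.9}$$

We take $\lambda$ so large that also $\varphi(1)<4\lambda^2$. If $\varphi$ never reaches the value $4\lambda^2$, then $|\Phi(x)|\le4\lambda^2$ whenever $x$ is a Lebesgue point. Otherwise let $r_0$ be the largest radius with $\varphi(r_0)=4\lambda^2$, and let $r_j=2^{-jn_0}r_0$. By (4.7) and (4.8), $E_\lambda(r_0)\le C\lambda^2$.

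We show by induction that $|\varphi(r_j)-4\lambda^2|\le\lambda^2$ for all $j$. As long as this holds, (4.9) applies, and $E_\lambda(r_j)\le C\lambda^{2-10j}$. We also have, for every $r$,

$$|\varphi(r/2)-\varphi(r)|\le C\min\big(1,\lambda E_\lambda(r)^{1/2}\big).$$

The first bound shows that $\varphi$ changes by at most $C\lambda^{3/2}$ between $r_0$ and $r_1$. The second bound and (4.9) show that, for $j\ge1$, it changes by at most

$$Cn_0\lambda^2E_\lambda(r_j)^{1/2}\le C\lambda^{9/2-5j}$$

between $r_j$ and $r_{j+1}$. The total change is at most $C\lambda^{3/2}\le\lambda^2$, which closes the induction. Hence $|\Phi|\le5\lambda^2$ a.e. in $B_2$.

*Step 2: $\nabla u$ is bounded in $B_1$.* We now fix $\mu\geq 1$ with $|\Phi|\le\mu^2$ in $B_2$, and we let constants depend on it. For centers $x\in B_1$, (4.7) and (4.8) give $E_\lambda(r)\le C$ for all $r\le1$ and all $\lambda\ge\lambda_0$. We fix $n\ge1$ so that the coefficient of $E_\lambda(1)$ in Lemma 4.2 is at most $1/4$. Then we choose a new large $\lambda$.

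Let $\ell(r)=|\langle\nabla u\rangle_r|$. If $\ell(r)\ge2\lambda$, then $f$ vanishes where $|\nabla u-\langle\nabla u\rangle_r|\le\lambda$. Hence $\langle f\rangle_r\le C\lambda^{-2}E_\lambda(r)$, and for large $\lambda$

$$E_\lambda(2^{-n}r)\le\tfrac12E_\lambda(r),\qquad|\ell(2^{-n}r)-\ell(r)|\le CE_\lambda(r)^{1/2}.$$

We may assume that $\ell(1)<3\lambda$. If $\ell(r_0)=3\lambda$ for some $r_0$, induction gives $|\ell(2^{-jn}r_0)-3\lambda|\le C\le\lambda$ for all $j$. Whether or not such an $r_0$ exists, $|\nabla u(x)|\le4\lambda$ at Lebesgue points $x\in B_1$.

Theorem 3.1 now applies in $B_1$. By translation and scaling, $u$ is smooth in all of $B_4$. ∎

## 5. Applications to elasticity

We now let $h$ be smooth and convex on $(0,\infty)$, and we set $h=+\infty$ on $(-\infty,0]$. A mapping $u\in W^{1,2}_{\rm loc}(\Omega,\mathbf R^2)$ with locally finite energy is a *local minimizer* if no compactly supported change decreases $I$. The Euler–Lagrange equation is not automatic in this setting, since $u+t\phi$ may have infinite energy for every $t\neq0$; see [Ba 02].

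**Theorem 5.1.** *Let $u$ be a local minimizer, and suppose that $\det\nabla u\ge\delta>0$ a.e. in an open set $U\subset\Omega$. Assume that either $\det\nabla u$ is bounded in $U$, or $h''(t)=O(t^{-3})$ as $t\to\infty$. Then $u$ is smooth in $U$ and is a classical solution of the Euler–Lagrange equation there.*

*Proof.* All the variations used below multiply the determinant by a factor in $[1/2,2]$. By cutting off $h''$, we can therefore replace $h$ by a function on $\mathbf R$ which satisfies (4.1), without changing any of the energies involved. In view of Theorem 4.1, it remains to verify (1.2) in $U$.

The variations $u(x+t\xi(x))$, with $\xi\in C_c^\infty(U,\mathbf R^2)$, give $\operatorname{div}T=0$. By (4.2), $\Phi\in L^p_{\rm loc}(U)$ for all $p<\infty$. The distortion $\mathcal K=|\nabla u|^2/J$ satisfies $\mathcal K\le2+2|\Phi|/J$. Since $J\ge\delta$, the functions $\mathcal K^2/J$, $\mathcal K^2J$ and $\mathcal K$ are locally integrable.

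By [IŠ 93], a planar $W^{1,2}$ mapping with integrable distortion is a holomorphic function composed with a homeomorphism. Hence $u$ is a local homeomorphism outside a discrete set. Let $B\Subset U$ be a disc on which $u$ is a homeomorphism. The inverse of a planar $W^{1,2}$ homeomorphism with $J>0$ a.e. is a Sobolev mapping, with gradient $(\nabla u)^{-1}$ at corresponding points, and the change of variables formula holds [HK 14]. Thus

$$\int_{u(B)}|\nabla u^{-1}|^4=\int_B\mathcal K^2/J<\infty .$$

For $\chi\in C_c^\infty(u(B),\mathbf R^2)$, the variations $u+t\,\chi\circ u$ in $B$ give

$$\int_B\sigma\cdot\nabla(\chi\circ u)=0 .\tag{5.1}$$

Moreover, by the Cauchy–Schwarz inequality and a change of variables,

$$\int_B|\nabla(\chi\circ u)|^2\le\Big(\int_{u(B)}|\nabla\chi|^4\Big)^{1/2}\Big(\int_B\mathcal K^2J\Big)^{1/2}.$$

Given $\phi\in C_c^\infty(B,\mathbf R^2)$, we approximate $\phi\circ u^{-1}$ in $W^{1,4}$ by such functions $\chi$. Then $\chi\circ u\to\phi$ uniformly and in $W^{1,2}$. Since $\sigma\in L^2(B)$, (5.1) gives $\int\sigma\cdot\nabla\phi=0$.

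Hence $\operatorname{div}\sigma=0$ outside a discrete set. Points have zero capacity and $\sigma\in L^2_{\rm loc}$, so the equation holds throughout $U$. ∎

*Remark.* For $h(t)=t^{-s}+ct$ with $s\ge1$, Theorem 5.1 shows that a minimizer can be singular only at points near which the determinant has essential infimum zero. For these energies, Ball's questions [Ba 02] on smoothness and on the Euler–Lagrange equation are thus reduced, in the interior, to his question on a positive lower bound for the determinant. Such a bound cannot follow from the equilibrium equations alone, since [BOP 91b] contains a singular $C^1$ equilibrium whose determinant vanishes at one point.
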